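\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lmm}[prop]{Lemma}
\newtheorem*{conj}{Conjecture}
\newtheorem{innermthm}{Theorem}
\newenvironment{mthm}[1]{\renewcommand\theinnermthm{#1}\innermthm}{\endinnermthm}
\newtheorem{innermcor}{Corollary}
\newenvironment{mcor}[1]{\renewcommand\theinnermcor{#1}\innermcor}{\endinnermcor}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{ex}[prop]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\std}{std}
\DeclareMathOperator{\fix}{fix}
\newcommand{\spi}{s\pi}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\E}{\mathbb{E}}

\title{The values of the stable primitivity rank}
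\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The stable primitivity rank $\spi(w)$ of an element $w$ of a free group is a lower bound for twice its stable commutator length.
Wilton conjectured that it always equals $\pi(w)-1$, where $\pi$ is the primitivity rank.
We show that this is false, and we determine all the pairs $(\pi(w),\spi(w))$: for every integer $p\geq3$ and every rational number $1<\sigma\leq p-1$, there is a word with $\pi(w)=p$ and $\spi(w)=\sigma$.
We also disprove the conjecture of Hanany and Puder on characters of symmetric groups under word measures.
The proofs rest on a class of words for which $\pi$ is computed by an integer programme, and $\spi$ by its linear relaxation.
\end{abstract}

\maketitle

\section{Introduction}

Stable commutator length compares a loop with the surfaces that it bounds.
If $F$ is a finitely generated free group, realised as the fundamental group of a rose $\Omega$, and $w\in F$ is nontrivial, then
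\[
\scl(w)=\inf_{\Sigma}\frac{-\chi(\Sigma)}{2n(\Sigma)}.
\]
Here $\Sigma$ ranges over compact oriented surfaces without disc or sphere components, mapping to $\Omega$ so that $\partial\Sigma$ covers $w$ with total degree $n(\Sigma)\geq1$.
Duncan and Howie \cite{dh} proved that $\scl(w)\geq\frac12$, and Calegari \cite{cal-rat} that the infimum is attained whenever it is finite.

One would like to explain the size of $\scl(w)$ in terms of the subgroups containing $w$.
For instance, Marchand \cite{marchand} showed that the inclusion of a $\pi_1$-injective subsurface in a surface with boundary is isometric for $\scl$.
This paper is about a conjectural explanation of a different kind, in which only the ranks of the subgroups matter.

\subsection*{Primitivity rank and stability}

The \emph{primitivity rank} $\pi(w)$, introduced by Puder \cite{puder}, is the least rank of a subgroup of $F$ containing $w$ as a nonprimitive element.
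It governs the number of fixed points of a $w$-random permutation \cite{pp}, and Louder and Wilton \cite{lw-neg} showed that it is the least rank of a nonfree subgroup of the one-relator group $F/\langle\!\langle w\rangle\!\rangle$.

Topologically, $\pi(w)-1$ is the least value of $-\chi(\Gamma)$, where $\Gamma$ is a graph immersed in $\Omega$ and irreducible relative to a closed lift of $w$.
Wilton \cite{wilton-rat} stabilised this in the way that $\scl$ stabilises genus: one allows distinct lifts of powers of $w$, of any total degree $d$, and takes the infimum of $-\chi(\Gamma)/d$.
The result is the \emph{stable primitivity rank} $\spi(w)$; precise definitions are in \S\ref{sec:ranks}.
It satisfies $\spi(w)\leq\pi(w)-1$ and $\spi(w)\leq2\scl(w)$.

\begin{conj}[Wilton \cite{wilton-rat}; see also \cite{ps1}]
For every nontrivial $w\in F$, we have $\spi(w)=\pi(w)-1$.
\end{conj}

There are several pieces of evidence for this.
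It holds when $\pi(w)\leq2$, by the $w$-cycles theorem of Helfer--Wise \cite{hw} and Louder--Wilton \cite{lw-stack}.
The uniform negative immersions theorem of Louder and Wilton \cite{lw-unif}, which underlies their proof of coherence for one-relator groups with $\pi(w)\geq3$, is a qualitative form of it: $\spi(w)>1$ whenever $\pi(w)\geq3$.
The conjecture also implies the inequality $2\scl(w)\geq\pi(w)-1$ conjectured by Heuer \cite{heuer}, which was checked for short words in \cite{ch}.
Finally, Wilton \cite{wilton-rat} proved that $\spi(w)$ is rational when it is finite.

Our main result is that the constraints already known are the only ones.

\begin{mthm}{A}[Values of the two ranks]
Let $p\geq3$ be an integer and let $\sigma$ be a rational number with $1<\sigma\leq p-1$.
Then there is an element $w$ of a finitely generated free group with
\[
\pi(w)=p\qquad\text{and}\qquad\spi(w)=\sigma.
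\]
The only other pairs $(\pi(w),\spi(w))$ with $w\neq1$ are $(1,0)$, $(2,1)$ and $(\infty,\infty)$.
\end{mthm}

In particular, Wilton's conjecture fails for every finite $p\geq3$, and no weakening of the form $\spi(w)\geq f(\pi(w))$ holds with $f(p)>1$.
The constant in the uniform negative immersions theorem must depend on the relator, however large its primitivity rank.

\begin{ex}\label{ex:intro}
For $p\geq3$ and $d\geq2$, consider the word
\begin{equation}\label{eq:wpd}
w_{p,d}=x\left(a_1^2\cdots a_{p-2}^2\,yx^dy^{-1}\right)^2
\end{equation}
in the free group of rank $p$.
We will see that $\pi(w_{p,d})=p$ and $\spi(w_{p,d})=1+\frac{p-2}{d}$.
Thus the word $x(a^2yx^2y^{-1})^2$, of length $13$, has $\pi=3$ and $\spi=\frac32$.
\end{ex}

For a general $\sigma$, the rank of our free group depends on $\sigma$.
Our examples do not contradict Heuer's inequality, for a reason explained in \S\ref{sec:extr}.

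\subsection*{Word measures}

Substituting independent uniformly random elements of the symmetric group $S_N$ for the letters of $w$ gives a random permutation; write $\E_w[\xi]$ for the expected value of a character $\xi$ on it.
A \emph{stable irreducible character} is the sequence of characters associated with the partitions $(N-d,\mu)$, where $\mu$ is a fixed partition of $d$.
Its dimension has order $N^d$.
Hanany and Puder \cite{hp} conjectured that, for all such $\xi$,
\begin{equation}\label{eq:hp}
\E_w[\xi]=O\left((\dim\xi)^{1-\pi(w)}\right).
\end{equation}
The case $d=1$ is the theorem of Puder and Parzanchevski \cite{pp}.
When $w$ is not a proper power, Hanany and Puder proved the bound $O(N^{-\pi(w)})$ for $d\geq2$, and Cassidy \cite{cassidy} proved the bound $O(1/\dim\xi)$.
Puder and Shomroni \cite{ps2} identified the best exponent for a given word with $\spi(w)$.
Without using these results, we prove:

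\begin{mthm}{B}[Slow decay of characters]
Let $p\geq3$ and $d\geq2$, and let $\xi_d$ be the irreducible character of $S_N$ associated with the partition $(N-d,1^d)$.
Then, as $N\to\infty$,
\[
\E_{w_{p,d}}[\xi_d]=(-1)^{d-1}\,d!\;N^{-(d+p-2)}\left(1+O(N^{-1})\right).
\]
\end{mthm}

The prediction of \eqref{eq:hp} is $O(N^{-d(p-1)})$, so the Hanany--Puder conjecture fails for all $d\geq2$ and $p\geq3$.
The bound $O(N^{-\pi(w)})$ is sharp for $d=2$, and the exponent in Cassidy's bound cannot be improved by assuming that $\pi(w)$ is large.

\subsection*{Further consequences}

Unlike $\pi(w)$, the stable primitivity rank cannot be read from the one-relator group.
The corresponding fact for $\scl$ was recently established by Semidetnov \cite{semidetnov}.

\begin{mcor}{C}
There are two one-relator presentations of the same group, on the same number of generators, whose relators have different stable primitivity ranks.
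\end{mcor}

Our method also gives the following.

\begin{mcor}{D}
Computing $\pi(w)$, given a finite alphabet and a word $w$, is NP-hard.
\end{mcor}

\subsection*{Strategy of proof}

In an irreducible pair, every edge is crossed at least twice.
Write $w_{p,d}=xv^2$.
The two copies of $v$ can be laid over one another at no cost in Euler characteristic, but the first letter $x$ needs a partner.
It finds one in the subword $x^d$ of $v$.
Bringing that subword next to $x$ forces us to build a surface bounded by $v$ and $x^d$, which costs $p-2$.
In degree one, this is paid in full.
In degree $d$, a single such surface supplies partners for all $d$ lifts of $x$.

To turn this into an exact computation, we introduce \emph{layered words}, which are built from several surfaces glued along powers of loops.
We show that every irreducible pair for a layered word is made of covers of those surfaces, and that the degrees that can occur are described by explicit linear inequalities.
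This is Theorem \ref{thm:main}.
Linear programming has been used to compute invariants of this type by Calegari \cite{cal-rat} and Wilton \cite{wilton-ess,wilton-rat}; the point here is that the programme can be designed, and that its integer points compute $\pi$.

\subsection*{Outline of the paper}

We define the two ranks in \S\ref{sec:ranks} and layered words in \S\ref{sec:layered}.
In \S\ref{sec:vectors}, we pass from irreducible pairs to solutions of the inequalities and back.
Theorem A and its companions are deduced in \S\ref{sec:values}, and Theorem B is proved in \S\ref{sec:chars}.
In \S\ref{sec:extr}, we return to extremal surfaces and $\scl$.

\section{Primitivity rank and its stable version}\label{sec:ranks}

\subsection{Irreducible pairs}

A \emph{core graph} is a finite graph, possibly disconnected or empty, in which every vertex has valence at least two.
A \emph{pair} $(\Gamma,\cL)$ is a core graph together with a finite list of immersed loops.
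Repetitions and proper powers are allowed, and the orientations of the loops play no role.

\begin{defi}
A pair $(\Gamma,\cL)$ is \emph{reducible} if there are a core graph $\Delta$ and a homotopy equivalence $\Gamma\to\Delta$ such that the images of the loops, after a free homotopy, cross some edge of $\Delta$ at most once in total.
Otherwise it is \emph{irreducible}.
\end{defi}

A pair is irreducible if and only if each of its components is.

\begin{lmm}[Algebraic criterion]\label{lmm:alg}
A connected pair $(\Gamma,\cL)$ is reducible if and only if either $\pi_1\Gamma$ has a nontrivial free splitting in which all the loops are elliptic, or $\Gamma$ is a circle and $\cL$ is a single loop going once round it.

In particular, if $\Gamma$ is not a circle, then irreducibility only depends on the set of conjugacy classes of maximal cyclic subgroups containing the loops.
\end{lmm}
\begin{proof}
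Splittings over the trivial group in which all the loops are elliptic correspond to edges, in some $\Delta$, that are not crossed.
Suppose that an edge $e$ is crossed exactly once, by a loop $\gamma$.
Then $e$ is nonseparating, $\pi_1\Gamma=\pi_1(\Delta\smallsetminus e)*\langle\gamma\rangle$, and the other loops lie in $\Delta\smallsetminus e$.
This is a splitting of the required kind unless the first factor is trivial, which is the case of the circle.
\end{proof}

\subsection{Whitehead graphs}

The \emph{Whitehead graph} of a pair at a vertex $q$ has one vertex for each half-edge at $q$, and one edge for each passage of a loop through $q$.
We call a graph \emph{$2$-connected} if it is connected, has at least two edges and has no cut vertex.
Such a graph has no separating edge.
Cycles of length at least two are $2$-connected, and $2$-connectedness is preserved by subdividing an edge or adding an edge parallel to an existing one.

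The next lemma goes back to Whitehead \cite{whitehead}.
We include the proof by splicing, as in \cite{manning,cm}.

\begin{lmm}[Whitehead's criterion]\label{lmm:wh}
\leavevmode
\begin{enumerate}
\item In an irreducible pair, every edge is crossed at least twice and every Whitehead graph is connected.
\item A pair whose Whitehead graphs are all $2$-connected is irreducible.
\end{enumerate}
\end{lmm}
\begin{proof}
(1) The first assertion is immediate.
A vertex with disconnected Whitehead graph can be blown up into an edge that no loop crosses.

(2) We may assume that $\Gamma$ is connected.
The loops pull back to a family of lines, with multiplicities, in its universal cover $T$.
For a finite subtree $K$, let $W(K)$ be the graph with a vertex for each edge of $T$ leaving $K$ and an edge for each line meeting $K$.

We claim that $W(K)$ is $2$-connected.
If $K$ is made of subtrees $K_1,K_2$ joined by an edge $e$, then $W(K)$ is obtained by deleting the vertex $e$ from $W(K_1)$ and $W(K_2)$ and joining the loose ends, of which there are at least two.
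By induction, each $W(K_i)-e$ is connected, so $W(K)$ is connected.
If $e'\neq e$ is a vertex of $W(K_1)$, then every component of $W(K_1)-\{e,e'\}$ is adjacent to $e$ in $W(K_1)$, hence is joined to $W(K_2)-e$.
So $e'$ is not a cut vertex of $W(K)$, and the same holds for vertices of $W(K_2)$.
This proves the claim.

Now let $\Gamma\to\Delta$ be a homotopy equivalence to a core graph.
An edge $f$ of the universal cover of $\Delta$ divides the ends of $T$ into two nonempty clopen sets.
For $K$ large, this induces a partition of the vertices of $W(K)$, which is crossed by at least two edges.
Hence at least two lines cross $f$.
\end{proof}

If all the Whitehead graphs are cycles, we say that $(\Gamma,\cL)$ is a \emph{surface pair}.
The mapping cylinder of the map $\coprod S^1\to\Gamma$ given by $\cL$ is then a compact surface with boundary $\coprod S^1$, and the pair is irreducible by Lemma \ref{lmm:wh}.

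\subsection{The two ranks}

Fix a basis of $F$.
A \emph{labelled graph} is a core graph with an immersion to the rose $\Omega$.
For a vertex $s$ and a reduced word $c$, we write $s\cdot c$ for the endpoint of the path reading $c$ from $s$, if that path exists.

Let $c$ be a nontrivial cyclically reduced word.
A \emph{$c$-set} is a set $S$ of vertices that is permuted by $s\mapsto s\cdot c$.
Its orbits are called \emph{$c$-cycles}.
A $c$-cycle $\gamma$ with $|\gamma|$ elements traces an immersed loop reading $c^{|\gamma|}$, and we write $\cL(S,c)$ for the list of these loops.
If $c$ is not a proper power, then neither is the loop of a $c$-cycle.

\begin{defi}
Let $w\neq1$ be cyclically reduced.
Its \emph{stable primitivity rank} is
\[
\spi(w)=\inf_{\Gamma,S}\frac{-\chi(\Gamma)}{|S|},
\]
where $\Gamma$ is a labelled graph and $S$ is a nonempty $w$-set such that $(\Gamma,\cL(S,w))$ is irreducible.
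As usual, $\inf\varnothing=\infty$.
\end{defi}

This is the formulation of \cite{ps1}: a $w$-set is what is called there an efficient diagram, and by Lemma \ref{lmm:alg}, irreducibility means that the diagram is algebraic and is not an isomorphism on any component.
In the notation of \cite{wilton-rat}, $1-\spi(w)$ is the maximal irreducible curvature of the presentation complex of $w$.

If $w$ is nonprimitive in a subgroup of least possible rank, then it lies in no proper free factor of that subgroup.
Hence the same infimum, restricted to $|S|=1$, is $\pi(w)-1$.

A connected $(\Gamma,S)$ amounts to a finitely generated subgroup $H\leq F$ and a finite $w$-invariant subset of $H\backslash F$.
So both ranks are invariant under automorphisms of $F$.
They are also unchanged by adding unused letters to the basis, by Lemma \ref{lmm:wh}(1).

We collect the known results; they are only needed for the last sentence of Theorem A.

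\begin{thm}\label{thm:known}
Let $w\neq1$.
\begin{enumerate}
\item If $w$ is a proper power, then $\pi(w)=1$ and $\spi(w)=0$. If $w$ is primitive, then both ranks are infinite. Otherwise $2\leq\pi(w)<\infty$.
\item \emph{(Helfer--Wise \cite{hw}, Louder--Wilton \cite{lw-stack})} If $w$ is not a proper power, then $\spi(w)\geq1$.
\item \emph{(Louder--Wilton \cite{lw-unif}; see also \cite{wilton-rat})} If $\pi(w)\geq3$, then $\spi(w)>1$.
\item \emph{(Wilton \cite{wilton-rat})} If $\spi(w)$ is finite, then it is rational.
\end{enumerate}
\end{thm}

\section{Layered words}\label{sec:layered}

\subsection{Pieces and legs}

Fix a finite set $Y$ of \emph{ground letters} and an integer $m\geq0$.
We define words $v_m,v_{m-1},\dots,v_0$ in that order.
For each $i$, choose an integer $g_i\geq0$ and a finite ordered set $J_i$ of \emph{legs}, such that
\[
\kappa_i=g_i+|J_i|-1\geq1.
\]
Each leg $j\in J_i$ is given an \emph{axis} $c_j\in Y\cup\{v_{i+1},\dots,v_m\}$ and an \emph{exponent} $k_j\in\mathbb{Z}\smallsetminus\{0\}$.
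Set
\begin{equation}\label{eq:piece}
v_i=a_{i,1}^2\cdots a_{i,g_i}^2\prod_{j\in J_i}t_jc_j^{k_j}t_j^{-1},
\end{equation}
where the $a_{i,r}$ and the $t_j$ are distinct new letters, called the \emph{own letters} of $v_i$.
We call $v_0$ a \emph{layered word} and we call $0,\dots,m$ its \emph{pieces}.
One can think of piece $i$ as a surface of Euler characteristic $-\kappa_i$ with $g_i$ crosscaps, whose boundary components read $v_i$ and the words $c_j^{k_j}$.

The elements of $Y\cup\{v_1,\dots,v_m\}$ are the \emph{axes}.
Each $v_i$ is cyclically reduced, and each of its own letters occurs in it exactly twice.
It follows that no axis is a proper power, and that no axis is conjugate to another or to the inverse of another.

Call \emph{outer corners} of $v_i$ the junctions between two consecutive own letters in the cyclic word $v_i$.
They join the half-edges
\begin{equation}\label{eq:outer}
a_{i,1}^{\mathrm{out}},\ a_{i,1}^{\mathrm{in}},\ \dots,\ a_{i,g_i}^{\mathrm{out}},\ a_{i,g_i}^{\mathrm{in}},\ \text{ and }\ t_j^{\mathrm{out}}\ \ (j\in J_i)
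\end{equation}
in a single cycle, in this order.
Each of these half-edges lies in two outer corners, one for each occurrence of its letter.

\subsection{Balanced vectors}

We attach to each axis $c$ a finite set of \emph{sheets}, each of which has a piece as its \emph{owner}:
\begin{itemize}
\item a leg $j\in J_i$ with $c_j=c$ contributes $|k_j|$ sheets $(j,r)$, for $r\in\mathbb{Z}/k_j$, owned by $i$;
\item if $c=v_l$, there is one more sheet, the \emph{own sheet}, owned by $l$.
\end{itemize}
We write $o(s)$ for the owner of a sheet $s$.

\begin{defi}
A vector $z=(z_0,\dots,z_m)\in\mathbb{R}_{\geq0}^{m+1}$ is \emph{balanced} if, for every axis $c$ and every sheet $s$ of $c$,
\begin{equation}\label{eq:bal}
z_{o(s)}\leq\sum_{s'\neq s}z_{o(s')},
\end{equation}
where $s'$ runs over the other sheets of $c$.
Its \emph{cost} is $\kappa(z)=\sum_i\kappa_iz_i$.
\end{defi}

The inequality is automatic for the sheets of a leg with $|k_j|\geq2$.
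A vector with entries in $\{0,1\}$ is balanced if and only if no axis has exactly one sheet whose owner is in the support.
In particular, the indicator function of the support of a balanced vector is balanced.

\begin{lmm}[Pairing sheets]\label{lmm:pairing}
Let $z$ be a rational balanced vector and let $c$ be an axis.
There are rational weights $\lambda_{ss'}\geq0$ on the unordered pairs of distinct sheets of $c$ such that $\sum_{s'\neq s}\lambda_{ss'}=z_{o(s)}$ for every $s$.
\end{lmm}
\begin{proof}
Form a circle out of arcs of lengths $z_{o(s)}$, one for each sheet.
By \eqref{eq:bal}, no arc is longer than half of the circle.
Let $\lambda_{ss'}$ be the length of the part of the arc $s$ that is antipodal to the arc $s'$.
\end{proof}

\section{Irreducible pairs and balanced vectors}\label{sec:vectors}

Throughout this section, $w=v_0$ is a layered word.

\subsection{Peeling}

The fact that own letters occur only twice makes a piece rigid, so that it can be cut off.

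\begin{lmm}[Peeling a piece]\label{lmm:peel}
Let $\Gamma$ be a labelled graph, $O$ a $v_i$-set, and $\cL_0$ a list of loops that do not use the own letters of $v_i$.
Assume that $(\Gamma,\cL_0\cup\cL(O,v_i))$ is irreducible.
Let $\Gamma'$ be obtained from $\Gamma$ by deleting $O$ and all the edges labelled by own letters of $v_i$.
Then:
\begin{enumerate}
\item For $j\in J_i$, the set $S_j=O\cdot t_j$ is a $c_j^{k_j}$-set in $\Gamma'$, and $|S_j|=|O|$.
\item $-\chi(\Gamma)=-\chi(\Gamma')+\kappa_i|O|$.
\item The graph $\Gamma'$, with the loops $\cL_0$ and $\cL(S_j,c_j^{k_j})$ for $j\in J_i$, is an irreducible pair.
\end{enumerate}
\end{lmm}
\begin{proof}
The loops of $O$ are concatenations of $|O|$ paths reading $v_i$ from distinct vertices.
Since $\Gamma$ is immersed in $\Omega$, a given occurrence of a letter in $v_i$ is read along a given edge by at most one of these paths.
By Lemma \ref{lmm:wh}(1), every edge labelled by an own letter is therefore crossed exactly once by each of the two occurrences of that letter.
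In particular, there are exactly $|O|$ edges with each such label.

Let $q\in O$.
The outer corner between the end of $v_i$ and its beginning appears at $q$.
Whenever an outer corner appears at $q$, so do its two neighbours in the cycle \eqref{eq:outer}, because the edges involved are crossed by both occurrences.
So the Whitehead graph at $q$ contains this whole cycle.
All the vertices of the cycle have valence two, and the Whitehead graph is connected, so it is equal to the cycle.

Thus the half-edges at each $q\in O$ are exactly those listed in \eqref{eq:outer}.
By counting, every $a_{i,r}$-edge joins $O$ to $O$, and every $t_j$-edge goes from $O$ to its complement.
This gives (2), since we delete $|O|$ vertices and $(g_i+|J_i|)|O|$ edges.
It also gives (1): every $t_j$-edge is followed by a path reading $c_j^{k_j}$, which avoids $O$, and then by a $t_j$-edge read backwards.

The loops in (3) are immersed and cover $\Gamma'$, which is therefore a core graph.
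Suppose that $\Gamma'\to\Delta$ is a homotopy equivalence after which they can be homotoped to cross an edge $e$ at most once.
Each $t_j$-edge is attached to $\Gamma'$ at a marked point of one of these loops.
Carrying the marked points along the homotopy, we attach $O$ and the deleted edges to $\Delta$, and obtain a core graph $\Delta^+$ with a homotopy equivalence $\Gamma\to\Delta^+$.
In $\Delta^+$, the loops of $O$ run over the new edges and, in total, once over each loop of each $S_j$.
So $e$ (or a part of it, if it has been subdivided) is crossed at most once by $\cL_0\cup\cL(O,v_i)$, a contradiction.
\end{proof}

\begin{prop}[From pairs to vectors]\label{prop:lower}
Let $S$ be a $w$-set in a labelled graph $\Gamma$, with $(\Gamma,\cL(S,w))$ irreducible.
Then there is a balanced vector $z$ with integer entries such that $z_0=|S|$ and $-\chi(\Gamma)=\kappa(z)$.
\end{prop}
\begin{proof}
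We peel the pieces in the order $0,1,\dots,m$.
For $1\leq l\leq m+1$, we construct a subgraph $\Gamma_l$ that does not use the own letters of $v_0,\dots,v_{l-1}$, with the following property:
\begin{itemize}
\item[$(*)$] for each leg $j\in J_i$ with $i<l$ and $c_j\in Y\cup\{v_l,\dots,v_m\}$, the graph $\Gamma_l$ contains a $c_j^{k_j}$-set $S_j$ of size $z_i$, and the loops of all these sets make $\Gamma_l$ an irreducible pair.
\end{itemize}
Set $z_0=|S|$.
Lemma \ref{lmm:peel} gives $\Gamma_1$.

Suppose that $\Gamma_l$ has been constructed, with $l\leq m$.
All the legs with axis $v_l$ belong to pieces $i<l$.
Let $\mathcal{C}(v_l)$ be the set of $v_l$-cycles meeting $S_j$ for one of these legs.
Discard the components of $\Gamma_l$ that are circles containing such a cycle; they contain no loop with another axis.
Let $O_l$ be the union of the remaining cycles of $\mathcal{C}(v_l)$, and set $z_l=|O_l|$.
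Replace the remaining loops with axis $v_l$ by $\cL(O_l,v_l)$.
This only affects components that are not circles, so the pair is still irreducible by Lemma \ref{lmm:alg}.
Now Lemma \ref{lmm:peel}, applied to $O_l$, gives $\Gamma_{l+1}$ satisfying $(*)$.

In $\Gamma_{m+1}$, every loop reads a power of a ground letter.
As the Whitehead graphs are connected, only one letter appears at each vertex, so all the components are circles.
For $c\in Y$, let $\mathcal{C}(c)$ be the set of $c$-cycles in $\Gamma_{m+1}$.
Circles have Euler characteristic zero, so Lemma \ref{lmm:peel}(2) gives $-\chi(\Gamma)=\kappa(z)$.

It remains to check that $z$ is balanced.
Fix an axis $c$.
For $\gamma\in\mathcal{C}(c)$ and a leg $j\in J_i$ with axis $c$, let $\mu_j(\gamma)$ be the number of times that the loops of $S_j$ run round $\gamma$.
Then
\[
\sum_\gamma\mu_j(\gamma)\,|\gamma|=|k_j|\,z_i,
\]
and $\mu_j(\gamma)\leq1$ if $|k_j|=1$.
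If $c=v_l$, we also set $\mu_{\mathrm{own}}(\gamma)=1$ for $\gamma\subseteq O_l$ and $\mu_{\mathrm{own}}(\gamma)=0$ otherwise, so that $\sum_\gamma\mu_{\mathrm{own}}(\gamma)|\gamma|=z_l$.

For every $\gamma$, the sum of all these multiplicities is at least two.
Indeed, either $\gamma$ spans a circle component of an irreducible pair and Lemma \ref{lmm:wh}(1) applies, or $\gamma\subseteq O_l$ and it also meets some $S_j$.
Hence a multiplicity that is at most one is bounded by the sum of the others.
Multiplying by $|\gamma|$ and summing over $\gamma$ gives \eqref{eq:bal} for the own sheet and for legs with $|k_j|=1$.
\end{proof}

\subsection{Attaching}

The reverse of peeling can always be performed.
Let $\Gamma$ be a labelled graph not using the own letters of $v_i$, with a list of loops $\cL_0$, and with $c_j^{k_j}$-sets $S_j$ of the same size $n$ for all $j\in J_i$.
To \emph{attach piece $i$}, add a set $O$ of $n$ new vertices, a loop labelled $a_{i,r}$ at each of them for each $r$, and $t_j$-edges realising a bijection $O\to S_j$ for each $j$.
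The result is a labelled graph in which $O$ is a $v_i$-set, and $-\chi$ has increased by $\kappa_in$.
We keep $\cL_0$, and we replace the loops of the sets $S_j$ by $\cL(O,v_i)$.

The Whitehead graph at a vertex of $O$ is the cycle \eqref{eq:outer}.
At an old vertex, the only change is that some edges are subdivided by the new half-edges $t_j^{\mathrm{in}}$.
Therefore attaching a piece preserves both the property of being a surface pair and that of having $2$-connected Whitehead graphs.

\begin{prop}[From integer vectors to subgroups]\label{prop:int}
Let $z\in\{0,1\}^{m+1}$ be balanced, with $z_0=1$.
Then there is an irreducible pair $(\Gamma,\cL(S,w))$ with $|S|=1$ and $-\chi(\Gamma)=\kappa(z)$.
\end{prop}
\begin{proof}
We only consider the pieces in the support of $z$, and their legs.
For each ground letter $c$ that is the axis of such a leg, take a circle reading $c$ once, and let $S_j$ be its vertex for all those legs.
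Then, for $l=m,\dots,1$, proceed as follows.
\begin{itemize}
\item If $z_l=1$, attach piece $l$, so that $O$ is a single vertex. Set $S_j=O$ for all the legs with axis $v_l$, and replace the loop of $O$ by the loops of those sets.
\item If $z_l=0$ and some leg has axis $v_l$, add a disjoint circle reading $v_l$ once, and let $S_j$ consist of its starting vertex for all those legs.
\end{itemize}
Finally, attach piece $0$ and let $S$ be its vertex.

Since $z$ is balanced, each added circle is traversed at least twice in total.
In the first case above, the loop of $O$ is replaced by loops running round it at least once, which at worst adds parallel edges to the Whitehead graphs.
So the Whitehead graphs are $2$-connected at every stage, and Lemma \ref{lmm:wh}(2) applies.
\end{proof}

\begin{prop}[From rational vectors to surfaces]\label{prop:surf}
Let $z$ be a rational balanced vector with $z_0=1$.
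Then there is a surface pair $(\Gamma,\cL(S,w))$ with $S\neq\varnothing$ and $-\chi(\Gamma)=\kappa(z)|S|$.
\end{prop}
\begin{proof}
Choose weights $\lambda_{ss'}$ for every axis as in Lemma \ref{lmm:pairing}, and let $Q\geq1$ be a common multiple of all the exponents.
We build a surface pair by treating the ground letters, then $v_m,\dots,v_1$.
Along the way, we maintain an integer $D\geq1$ such that:
\begin{itemize}
\item every leg $j\in J_i$ whose axis has been treated, and whose piece has not yet been attached, has a $c_j^{k_j}$-set $S_j$ of size $Dz_i$, and the loops of the pair are those of these sets;
\item $-\chi$ is the sum of $D\kappa_iz_i$ over the pieces attached so far.
\end{itemize}
Passing to a finite cover of constant degree, for instance a disjoint union of copies, preserves this when $D$ is multiplied by the degree.
We start with the empty graph and $D=1$.

To treat an axis $c=v_l$, first attach piece $l$.
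This gives a $v_l$-set $O$ of size $Dz_l$.
We can arrange that all its cycles have size divisible by $Q$.
Indeed, the circle reading $v_l^Q$ embeds in a finite cover of $\Omega$ \cite{hall}, so $v_l$ has order divisible by $Q$ in some finite quotient of $F$; we pull back the corresponding regular cover of $\Omega$.
After taking disjoint copies, we can then divide the cycles of $O$ into classes, one for each sheet $s$ of $c$ other than the own sheet, of total size $D\lambda_{\mathrm{own},s}$.
Assign the sheet $s$ to the cycles in its class.
If $c$ is a ground letter, skip this paragraph.

Next, for each pair $\{s,s'\}$ of sheets of $c$ not containing the own sheet, add $D\lambda_{ss'}/Q$ disjoint circles reading $c^Q$, and assign both $s$ and $s'$ to each of these new $c$-cycles.
(Take copies beforehand to make these numbers integers.)

Choose an origin $q_\gamma$ in each of the $c$-cycles $\gamma$ considered above.
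If $\gamma$ has been assigned the sheet $(j,r)$, put in $S_j$ the vertices $q_\gamma\cdot c^n$ with $n\equiv r\pmod{k_j}$.
They form one $c^{k_j}$-cycle, of size $|\gamma|/|k_j|$, whose loop goes once round $\gamma$.
Different sheets of the same leg contribute disjoint sets.
The cycles assigned to a given sheet of $j\in J_i$ have total size $Dz_i$, and $j$ has $|k_j|$ sheets, so $|S_j|=Dz_i$.
Each loop of $O$ has been replaced by exactly one loop with the same image, and each new circle is traversed exactly twice.
So we still have a surface pair.

Once all the axes have been treated, attach piece $0$.
Its vertices form a $w$-set $S$ of size $D$, and $-\chi(\Gamma)=D\kappa(z)$.
\end{proof}

\section{The values of the two ranks}\label{sec:values}

\subsection{Main theorem}

\begin{thm}\label{thm:main}
If $w$ is a layered word, then
\begin{align*}
\spi(w)&=\min\left\{\kappa(z)\mid z\in\mathbb{R}_{\geq0}^{m+1}\text{ balanced},\ z_0=1\right\},\\
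\pi(w)-1&=\min\left\{\kappa(z)\mid z\in\{0,1\}^{m+1}\text{ balanced},\ z_0=1\right\},
\end{align*}
with $\min\varnothing=\infty$.
If $\spi(w)$ is finite, then it is attained by a surface pair.
\end{thm}
\begin{proof}
Given an irreducible pair $(\Gamma,\cL(S,w))$, let $z$ be as in Proposition \ref{prop:lower}.
Then $z/|S|$ is balanced and has cost $-\chi(\Gamma)/|S|$.
If $|S|=1$, then the indicator function of the support of $z$ is balanced and has cost at most $-\chi(\Gamma)$.
This proves both inequalities $\geq$.

The first minimum is that of a rational linear programme, so it is attained at a rational vector if it is finite.
Propositions \ref{prop:surf} and \ref{prop:int} now give the reverse inequalities.
\end{proof}

\subsection{Prescribing the ranks}

We start with Example \ref{ex:intro}.

\begin{prop}\label{prop:wpd}
For $p\geq3$ and $d\geq2$, we have $\pi(w_{p,d})=p$ and $\spi(w_{p,d})=1+\frac{p-2}{d}$.
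\end{prop}
\begin{proof}
Consider the layered word with one ground letter $x$ and two pieces:
\[
v_1=b_1^2\cdots b_{p-2}^2\,t_3x^dt_3^{-1},\qquad v_0=t_1xt_1^{-1}\,t_2v_1^2t_2^{-1}.
\]
Put $s=t_1^{-1}t_2$, $a_r=sb_rs^{-1}$ and $y=st_3$.
Then $x,y,a_1,\dots,a_{p-2},s,t_1$ is a basis, and $t_1^{-1}v_0t_1=w_{p,d}$.
So $v_0$ and $w_{p,d}$ have the same ranks.

A vector is balanced if and only if $z_0\leq dz_1$ (axis $x$) and $z_1\leq2z_0$ (axis $v_1$).
Its cost is $z_0+(p-2)z_1$.
With $z_0=1$, the real minimum is at $z_1=1/d$ and the integer one at $z_1=1$.
\end{proof}

To reach every rational number, we add two pieces which lower the cost in high degree but are of no use in degree one.

\begin{mthm}{A}[Values of the two ranks]
Let $p\geq3$ be an integer and let $\sigma$ be a rational number with $1<\sigma\leq p-1$.
Then there is an element $w$ of a finitely generated free group with $\pi(w)=p$ and $\spi(w)=\sigma$.
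The only other pairs $(\pi(w),\spi(w))$ with $w\neq1$ are $(1,0)$, $(2,1)$ and $(\infty,\infty)$.
\end{mthm}
\begin{proof}
Since $\sigma>1$, we can choose an integer $K\geq2$ such that
\[
\alpha=\frac{(\sigma-1)(2K+1)-(p-2)}{2}>2.
\]
Write $\alpha=2+b/L$ with integers $b\geq1$ and $L\geq2$.
Let $w$ be the layered word with ground letters $x,y$ and the following pieces.
\[
\begin{array}{c|c|l|c}
i&g_i&\text{legs }c_j^{k_j}&\kappa_i\\\hline
0&0&x,\ v_1^2&1\\
1&p-3&x,\ v_2^2&p-2\\
2&0&x^K,\ y,\ v_3^2&2\\
3&b&y^L&b
\end{array}
\]
A nonnegative vector with $z_0=1$ is balanced if and only if
\begin{gather*}
1\leq z_1+Kz_2,\qquad z_1\leq1+Kz_2,\qquad z_2\leq Lz_3,\\
z_1\leq2,\qquad z_2\leq2z_1,\qquad z_3\leq2z_2.
\end{gather*}
The first line comes from the axes $x$ and $y$, and the second from $v_1$, $v_2$ and $v_3$.

These inequalities force $z_1>0$, and they are satisfied by $(1,1,0,0)$.
By Theorem \ref{thm:main}, $\pi(w)-1=1+(p-2)$.

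For any real solution, we have
\begin{align*}
\kappa(z)&\geq1+(p-2)z_1+\alpha z_2\\
&=1+(\sigma-1)(z_1+Kz_2)+\frac{p-1-\sigma}{2}(2z_1-z_2)\ \geq\ \sigma.
\end{align*}
Equality holds for the balanced vector
\[
z=\left(1,\ \frac{1}{2K+1},\ \frac{2}{2K+1},\ \frac{2}{L(2K+1)}\right).
\]
Hence $\spi(w)=\sigma$.

The last assertion follows from Theorem \ref{thm:known} and the inequality $\spi\leq\pi-1$.
The three exceptional pairs are realised by $x^2$, $[x,y]$ and $x$.
\end{proof}

\subsection{Presentations and complexity}

\begin{mcor}{C}
There are two one-relator presentations of the same group, on the same number of generators, whose relators have different stable primitivity ranks.
\end{mcor}
\begin{proof}
Start with the presentation with relator $w_{p,d}$.
Add a generator $u$ equal to $a_1^2\cdots a_{p-2}^2yx^dy^{-1}$, and eliminate $x=u^{-2}$.
This yields a presentation on $p$ generators with relator
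\[
w'=a_1^2\cdots a_{p-2}^2\,yu^{-2d}y^{-1}u^{-1}.
\]
After adding a letter and changing basis as in Proposition \ref{prop:wpd}, $w'$ is conjugate to the layered word with a single piece, with $g_0=p-2$ and legs $u^{-2d}$ and $u^{-1}$.
The vector $z_0=1$ is balanced, so $\spi(w')=p-1>\spi(w_{p,d})$.
\end{proof}

\begin{mcor}{D}
Computing $\pi(w)$, given a finite alphabet and a word $w$, is NP-hard.
\end{mcor}
\begin{proof}
Let $G$ be a simple graph with vertices $1,\dots,m$, where $m\geq2$.
Take a ground letter $x_e$ for each edge $e$.
Give piece $i\geq1$ a leg $x_e^2$ for each edge $e$ at $i$, and choose $g_i$ so that $\kappa_i=m$.
Give piece $0$ the legs $x_e$ for all $e$ and $v_i^2$ for all $i\geq1$, with $g_0=0$.
The resulting word $w$ can be written down in polynomial time.

A vector in $\{0,1\}^{m+1}$ with $z_0=1$ is balanced if and only if $z_i+z_{i'}\geq\frac12$ for every edge $\{i,i'\}$, that is, if and only if its support contains a vertex cover of $G$.
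So $\pi(w)=1+\kappa_0+m\tau$, where $\tau$ is the least size of a vertex cover.
Computing $\tau$ is NP-hard \cite{karp}.
\end{proof}

\section{Characters of symmetric groups}\label{sec:chars}

For a class function $\psi$ on $S_N$, write $\psi^{(k)}(h)=\psi(h^k)$.
Let $\fix$ be the permutation character and let $\std=\fix-1$.
We use the following classical facts: all the irreducible characters of $S_N$ are real with Frobenius--Schur indicator $1$, and $\xi_d$ is the character of the exterior power $\Lambda^d\std$, which is irreducible and nontrivial for $1\leq d\leq N-1$.

\begin{lmm}[Frobenius formula]\label{lmm:frob}
For every irreducible character $\xi$ of $S_N$,
\[
\E_{w_{p,d}}[\xi]=\frac{1}{\dim\xi}\sum_\psi\frac{\langle\xi^{(2)},\psi\rangle\,\langle\xi,\psi^{(d)}\rangle}{(\dim\psi)^{p-2}},
\]
where $\psi$ runs over the irreducible characters.
\end{lmm}
\begin{proof}
Write $w_{p,d}=xu^2$ and condition on $x$.
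The law of $u$ is then invariant under conjugation, so by Schur's lemma
\[
\E\left[\xi(xu^2)\mid x\right]=\frac{\xi(x)}{\dim\xi}\,\E\left[\xi(u^2)\mid x\right]
=\frac{\xi(x)}{\dim\xi}\sum_\psi\langle\xi^{(2)},\psi\rangle\,\E\left[\psi(u)\mid x\right].
\]
In the representation with character $\psi$, the average of $a^2$ over $a\in S_N$ is the scalar $1/\dim\psi$.
Hence $\E[\psi(u)\mid x]=\psi(x^d)/(\dim\psi)^{p-2}$, and it remains to average over $x$.
\end{proof}

\begin{lmm}[The standard term]\label{lmm:std}
If $N\geq d+2$, then $\langle\xi_d^{(2)},\std\rangle=1$ and $\langle\xi_d,\std^{(d)}\rangle=(-1)^{d-1}$.
\end{lmm}
\begin{proof}
By Frobenius reciprocity, $\langle\xi_d^{(2)},\fix\rangle$ is the average of $\xi_d(h^2)$ over $h\in S_{N-1}$.
The restriction of $\xi_d$ to $S_{N-1}$ has two irreducible constituents, so this average is $2$.
As $\langle\xi_d^{(2)},1\rangle=1$, the first equality follows.

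Let $n_j(h)$ be the number of $j$-cycles of $h$.
Then $\fix^{(d)}=\sum_{j\mid d}jn_j$, and
\[
P_h(t)=\sum_{e\geq0}(-t)^e\xi_e(h)=\frac{1}{1-t}\prod_j(1-t^j)^{n_j(h)}.
\]
The average of $P_h(t)$ over any symmetric group is $1$.
The average of $jn_j(h)P_h(t)$ over $S_N$ is the average of $P_h(t)$ over the permutations containing a given $j$-cycle, which is $1-t^j$ for $j<N$.
Taking the coefficient of $t^d$, we find that $\langle\xi_d,jn_j\rangle$ is $(-1)^{d-1}$ if $j=d$ and zero if $j<d$.
Since $\langle\xi_d,1\rangle=0$, this gives the second equality.
\end{proof}

\begin{mthm}{B}[Slow decay of characters]
For $p\geq3$ and $d\geq2$,
\[
\E_{w_{p,d}}[\xi_d]=(-1)^{d-1}\,d!\;N^{-(d+p-2)}\left(1+O(N^{-1})\right).
\]
\end{mthm}
\begin{proof}
We estimate the sum in Lemma \ref{lmm:frob}.
The trivial character contributes zero, and by Lemma \ref{lmm:std}, the character $\std$ contributes $(-1)^{d-1}(N-1)^{-(p-2)}$.

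For any character $\phi$ and any irreducible $\psi$, the number $\langle\phi^{(k)},\psi\rangle$ is the trace of a cyclic permutation of the tensor factors on the multiplicity space of $\psi$ in $\phi^{\otimes k}$.
So $|\langle\phi^{(k)},\psi\rangle|\leq\langle\phi^k,\psi\rangle$.
In particular, only constituents $\psi$ of $\fix^{2d}$ contribute to the sum.
For fixed $k$, the norm $\langle\fix^k,\fix^k\rangle$ is at most the number of partitions of a set of size $2k$.
Therefore the number of contributing $\psi$, and both inner products, are bounded independently of $N$.

The constituents of $\fix^{2d}$ correspond to partitions with at most $2d$ boxes outside the first row.
By the hook length formula, those other than $1$ and $\std$ have dimension at least a constant times $N^2$.
They contribute $O(N^{-2(p-2)})$ in total.
Dividing by $\dim\xi_d=\binom{N-1}{d}$ completes the proof.
\end{proof}

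\section{Extremal surfaces and scl}\label{sec:extr}

We finish by comparing our examples with the admissible surfaces that compute $\scl$.
By Theorem \ref{thm:main}, the value $\sigma$ in Theorem A is attained by a surface pair.
The conjecture therefore fails even if one only allows surfaces in the definition of $\spi$.

Such a surface $\Sigma$ is $\pi_1$-injective, and after passing to a component and a double cover, we may assume that it is connected and oriented.
It is then admissible for $w$ in the sense of \cite{marchand}, where no sign is imposed on the degrees of the boundary components.
The difference with $\scl$ is that $\spi$ adds up the absolute values of these degrees.
The cancellation between them disappears in a finite cover.

Given a subgroup $F'\leq F$ of finite index, the \emph{elevations} of $w$ are the conjugacy classes in $F'$ traced by the $w$-cycles of the corresponding cover of $\Omega$.
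The \emph{degree} of an elevation is the size of its cycle.

\begin{cor}\label{cor:virtual}
Let $w$ be a layered word with $\spi(w)<\infty$.
Then there are a subgroup $F'\leq F$ of finite index, distinct elevations $\gamma_1,\dots,\gamma_n$ of $w$ of total degree $d\geq1$, and signs $\varepsilon_1,\dots,\varepsilon_n$, such that
\[
2\scl_{F'}\left(\varepsilon_1\gamma_1+\dots+\varepsilon_n\gamma_n\right)=d\cdot\spi(w).
\]
\end{cor}
\begin{proof}
Let $\Sigma$ be a connected oriented surface as above, coming from a pair $(\Gamma,\cL(S,w))$ that attains $\spi(w)$.
By Hall's theorem \cite{hall}, $\Gamma$ embeds in a finite connected cover of $\Omega$.
Let $F'$ be the fundamental group of this cover.
The cycles of $S$ are distinct elevations of total degree $|S|$, and $\partial\Sigma$ is a signed sum of them.
The subgroup $\pi_1\Sigma$ is a free factor of $F'$, hence a retract, so it is isometrically embedded for $\scl$.
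Finally, $\scl_{\pi_1\Sigma}(\partial\Sigma)=-\chi(\Sigma)/2$ by \cite[Lemma 4.62]{cal-scl}.
\end{proof}

If all the signs are equal, then monotonicity of $\scl$ under $F'\hookrightarrow F$ bounds the left-hand side below by $2d\scl(w)$, and Heuer's inequality would bound this in turn by $d(\pi(w)-1)$.
Theorem A and Corollary \ref{cor:virtual} show that, once signs are allowed, the left-hand side can be less than $(1+\varepsilon)d$ for any $\varepsilon>0$, with $\pi(w)$ as large as we like.
Any lower bound for $\scl$ that grows with the primitivity rank must therefore make use of the orientation of the boundary.

\end{document}
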